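\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\Ig}{\mathrm{Ig}}
\newcommand{\ord}{\mathrm{ord}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
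\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}

\subjclass[2020]{14H10, 14G17, 14M20, 11F46}
\keywords{moduli of curves, uniruledness, Cartier operator, Smith theory, Siegel modular forms}
\title[Non-uniruled moduli of pointed curves in a fixed characteristic]{On the non-uniruledness of moduli spaces of pointed curves in a fixed positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the moduli spaces $M_{g,n}$ in a fixed characteristic $p \geq 7$, allowing inseparable unirulings. We show that:
\begin{enumerate}
\item $M_{g,n}$ is not uniruled if $g-1$ is a power of $p$ and $n > \max(15,2p-5)(g-1)$, so non-uniruled moduli spaces of curves occur in arbitrarily large genus (genus one was treated in \cite{Saw19});
\item the condition $n > 13(g-1)$ suffices whenever the elliptic cusp form of weight $18$ is ordinary at $p$.
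\end{enumerate}
The proof moves top forms from genus $2$ to genus $p^m+1$ along the locus of \'etale $\bZ/p^m\bZ$-covers, compatibly with the Cartier operator.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

Over the complex numbers, the moduli space $M_{g,n}$ of $n$-pointed curves of genus $g$ is not uniruled once $g \geq 24$, because $M_g$ is then of general type \cite{HM82, EH87}. This argument breaks down in characteristic $p>0$. Pluricanonical forms only obstruct separable unirulings, and a variety of general type can even be unirational \cite{Shi74}. One is thus led to ask whether, for a given prime $p$, all moduli spaces of curves of large genus could be uniruled in characteristic $p$.

The main result on this circle of problems is due to Sawin \cite{Saw19}, who proved that $M_{1,n}$ is not uniruled for $n \geq p \geq 11$ and asked what happens to $M_g$ for large $g$. His obstruction, a variant of those of \cite{Eke83, Esn03}, is a Frobenius eigenvalue that is not divisible by $p$, and he finds one through Deligne's description of the cohomology in terms of modular forms. The same strategy is available in genus two, where the relevant cohomology is also known \cite{FvdG04, Pet15}. There is no such description in large genus, and we know of no result in the literature that covers infinitely many genera in one characteristic. Our first theorem does so for every $p \geq 7$.

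From now on, we work over an algebraically closed field of characteristic $p$, and $M_{g,n}$ is the coarse moduli space. Unirulings are \textbf{not} assumed to be separable.

\begin{thmA}\label{thmA}
Let $p \geq 7$, and let $g = p^m+1$ for some $m \geq 0$. Then $M_{g,n}$ is not uniruled for
\[ n > \max(15,\,2p-5)\cdot(g-1). \]
If $p$ does not divide the $p$-th coefficient of the normalized cusp form of weight $18$ for $\SL_2(\bZ)$, the same holds for $n > 13(g-1)$.
\end{thmA}

In particular, none of these spaces is unirational. The prime $7$ is included, although it is out of reach of the method of \cite{Saw19} in genus one. Theorem \ref{thmA} follows from a more precise statement, in which a single modular form accounts for all $m$ at once. Let $S_{j,w}$ be the space of Siegel cusp forms of weight $\Sym^j \otimes \det^w$ for $\Sp_4(\bZ)$. We call a Hecke eigenform \emph{$p$-ordinary} if its $T(p)$-eigenvalue is a unit at some prime above $p$.

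\begin{thmA}\label{thmB}
Let $p \geq 7$, and assume that $S_{j,w}$ contains a $p$-ordinary eigenform, where $j<p$ and $w \geq 5$. If $g = p^m+1$ for some $m \geq 0$, then $M_{g,n}$ is not uniruled for $n > (j+2w-7)(g-1)$.
\end{thmA}

We compute no cohomology of $M_{g,n}$. The obstruction we use is a regular top form that no power of the Cartier operator kills (see \cite{PZ21} and \cite[Section 3]{Bau26}). To produce one, put $q=p^m$ and consider the curves of genus $q+1$ that are \'etale $\bZ/q\bZ$-covers of a curve of genus two. The group acts on the deformation space of such a curve by permuting $q$ blocks of three coordinates. As a result, an invariant top form restricts on the fixed locus to the $q$-th power of a top form, and taking this $q$-th root commutes with the Cartier operator (Proposition \ref{brauer}). Since the ordinary locus of the Satake compactification is affine, enough forms in genus two arise in this way.

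\begin{rem}
Sawin's question for the unpointed spaces $M_g$ remains open. Our construction needs marked points, among other things to remove poles along the non-ordinary locus. We also make no claim for $p \leq 5$, or when $g-1$ is not a power of $p$.
\end{rem}

\section{Notations and definitions}

We fix an algebraically closed field $k$ of characteristic $p \geq 7$. If $Y$ is a reduced equidimensional $k$-scheme of finite type, $k(Y)$ is the product of the function fields of its components. We write $\omega_Y$ (for $Y$ smooth) and $\omega_{k(Y)}$ for differential forms of top degree over $k$. The Cartier operator $C$ acts on them, and in local coordinates $x_1,\dots,x_d$ it is given by
\begin{equation}\label{cartier}
C\Big(\sum_\mu a_\mu x^\mu \frac{dx}{x}\Big) = \sum_\mu a_{p\mu}^{1/p}x^\mu\frac{dx}{x}, \qquad \frac{dx}{x} = \frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_d}{x_d}.
\end{equation}
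It satisfies $C(h^p\eta)=hC(\eta)$, and it commutes with pullback and trace along finite separable extensions. Its iterate $C^e$ is the duality trace of the $e$-th power of Frobenius. If $V$ is an $\bF_p$-vector space, $C$ acts on $\omega_{k(Y)}\otimes_{\bF_p}V$ through the first factor.

A valuation $\nu$ of a function field over $k$ is \emph{divisorial} if its ring $\cO_\nu$ is the local ring of a smooth variety at a point of codimension one. We denote by $\omega_\nu$ the module of top forms regular at $\nu$. It is stable under $C$, and for any rational top form $\eta$, the form $C^e\eta$ has at most a simple pole at $\nu$ for $e\gg0$. Recall that the restriction of a divisorial valuation to a subfield containing $k$ is trivial or divisorial. Recall also that the trace along a finite separable extension of a form regular at all valuations above $\nu$ is regular at $\nu$.

\begin{defn}
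Let $K$ be a function field over $k$, and let $\eta\in\omega_K$.
\begin{enumerate}
\item We call $\eta$ \emph{nilpotent} if $C^e\eta=0$ for some $e$. The same word is used for elements of $\omega_K\otimes V$.
\item We call $\eta$ \emph{eventually regular} if for every finite separable extension $L/K$ and every divisorial valuation $\nu$ of $L$, we have $C^e\eta\in\omega_\nu$ for $e\gg0$.
\end{enumerate}
For a finite product of function fields, we impose these conditions on every factor.
\end{defn}

Let $J\to Y$ be a semi-abelian scheme of relative dimension $g$ with Hodge bundle $E$. The Verschiebung induces a map $c\colon E\to F^*E$, which is the relative Cartier operator when $J$ is the Jacobian of a smooth curve. We call a section $v$ of $E$ \emph{logarithmic} if $c(v)=F^*v$, and we call $J$ \emph{ordinary} if $c$ is an isomorphism. In that case, the logarithmic sections form an \'etale $\bF_p$-local system of rank $g$ which generates $E$. Given an $\bF_p$-vector space $V$ of dimension $g$, a \emph{$V$-framing} is an isomorphism from $V$ to this local system. We apply these terms to a stable curve $X$ through $\Pic^0(X)$, whose Hodge bundle is the space of sections of the dualizing sheaf.

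For $g \geq 2$, let $A_g^*$ be the minimal compactification of the moduli space of principally polarized abelian varieties over $k$ (see \cite[Section V.2]{FC90}). A generically principally polarized semi-abelian scheme over a normal base defines a morphism to $A_g^*$, sending a point to the abelian part of its fiber. The ordinary locus $A_g^{*,\ord}$ is affine, because it is the non-vanishing locus of the Hasse invariant, a power of which is a section of an ample line bundle.

\section{Non-uniruledness and Igusa covers}

We begin with the obstruction to uniruledness. It is stated for function fields, since $M_{g,n}$ has wild quotient singularities and we do not have a resolution at our disposal.

\begin{lem}\label{trace}
Let $K$ be a function field over $k$, and let $K'$ be a finite \'etale $K$-algebra. The trace of an eventually regular element of $\omega_{K'}$ is eventually regular.
\end{lem}
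\begin{proof}
Traces commute with $C$ and with base change to a finite separable extension $L/K$. Moreover, a divisorial valuation of $L$ has only finitely many extensions to $L\otimes_KK'$.
\end{proof}

The inseparable part of the next proof is the factorization of Frobenius used in \cite[Section 3]{Bau26}.

\begin{prop}\label{criterion}
Let $Y$ be a variety. If $\omega_{k(Y)}$ contains an eventually regular form $\eta$ that is not nilpotent, then $Y$ is not uniruled.
\end{prop}
\begin{proof}
Otherwise, $k(Y)$ has a finite extension of the form $L=K_0(t)$ with $t$ transcendental over $K_0$. Let $K$ be the separable closure of $k(Y)$ in $L$, and choose $r$ with $L^{p^r}\subseteq K$. The field $L^{p^r}$ is the function field of a projective line $\bP$ over $K_0^{p^r}$. Let $Y'\to\bP$ be its normalization in $K$. This is a localization of a finite morphism of smooth $k$-varieties, so it has a duality trace on top forms over $k$.

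The closed points of $Y'$ are divisorial valuations of $K$, and $\eta$ has a pole at finitely many of them. Hence $C^e\eta\in H^0(Y',\omega_{Y'})$ for some $e$. The trace of this form lies in $H^0(\bP,\omega_{\bP})=H^0(\bP,\cO(-2))=0$. As $K^{p^r}\subseteq L^{p^r}\subseteq K$, the map $C^r$ on $\omega_K$ factors through this trace. Thus $C^{e+r}\eta=0$, a contradiction.
\end{proof}

Let $g\geq2$, let $V$ be an $\bF_p$-vector space of dimension $g$, and put $G=\GL(V)$. The \emph{Igusa cover} $I$ is the moduli stack of ordinary stable curves of genus $g$ with a $V$-framing. It is a $G$-torsor over the ordinary locus of $\overline{\cM}_g$. We write $I^\circ\subseteq I$ for the locus of smooth curves, and we set $R=H^0(I,\cO_I)$.

\begin{lem}\label{igusa}
The stack $I$ is a smooth scheme, and $R$ is a finitely generated $k$-algebra. The morphism $I\to\Spec R$ is proper, and its restriction to $I^\circ$ is an open immersion.
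\end{lem}
\begin{proof}
Let $\alpha$ be an automorphism of a framed stable curve $X$. The formal group of $\Pic^0(X)$ is a formal torus, and $V$ is the reduction modulo $p$ of its character lattice $\bZ_p^g$. Since $\alpha$ has finite order and the kernel of $\GL_g(\bZ_p)\to\GL_g(\bF_p)$ is torsion-free, $\alpha$ acts trivially on this formal group, hence on $\Pic^0(X)$. So $\alpha$ is the identity by \cite[Theorem 1.13]{DM69}. Therefore $I$ is a smooth algebraic space. It is finite over an open subset of the coarse space $\overline{M}_g$, so it is a scheme.

The Torelli morphism $I\to A_g^{*,\ord}$ is proper with affine target, and it is quasi-finite on $I^\circ$. The other assertions follow from Stein factorization and Zariski's main theorem.
\end{proof}

Let $\cX\to I$ be the universal curve, and let $\cX^n$ be its $n$-th fiber power over $I^\circ$. The framing turns the elements of $V$ into relative differentials on $\cX$. The group $G$ acts on the right on $I$ and $\cX$ by changing the framing. It thus acts on the left on functions and forms by pullback, and on $V$ this is the tautological action. Taking the $i$-th factor of a tensor as a differential in the $i$-th point gives a $G$-equivariant injection
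\[ \omega_{k(I)}\otimes_{\bF_p} V^{\otimes n}\hookrightarrow\omega_{k(\cX^n)}. \]
It is compatible with the Cartier operator:
\begin{equation}\label{product}
C(s\otimes v)=C(s)\otimes v \qquad\text{for } s\in\omega_{k(I)},\ v\in V^{\otimes n}.
\end{equation}
Indeed, \eqref{cartier} says that $C(h\,dx_1\wedge\dots\wedge dx_d)$ has coefficient $\big(\prod_i(-\partial_{x_i}^{p-1})h\big)^{1/p}$, while a relative differential $h\,dx$ is logarithmic exactly when $-\partial_x^{p-1}h=h^p$.

Fix a generator $\delta$ of the line of alternating tensors in $V^{\otimes g}$, so that $\gamma\delta=\det(\gamma)\delta$ for $\gamma\in G$. The role of $\delta$ is to cancel poles along the non-ordinary locus, as in the control theorems of Hida theory \cite{Hid02}.

\begin{lem}\label{regular}
Let $n\geq g$. For $s\in H^0(I,\omega_I)$ and $v\in V^{\otimes(n-g)}$, the form $s\otimes\delta\otimes v\in\omega_{k(\cX^n)}$ is eventually regular.
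\end{lem}
\begin{proof}
Let $K_0$ be the function field of a component of $I$, and let $X$ be the universal curve over $K_0$. Let $L$ be a finite separable extension of $K_0(X^n)$, let $\nu$ be a divisorial valuation of $L$, and let $\nu_0=\nu|_{K_0}$. If $\nu_0$ is trivial, then $\nu$ has a center on $X^n$, where our form is regular. So we assume that $\nu_0$ is divisorial, with uniformizer $t$.

We first prove the following: \emph{if $X$ has a stable model over $\cO_{\nu_0}$ with Hodge module $E_0$, then all elements of $\omega_{\nu_0}\otimes E_0^{\otimes n}$ are regular at $\nu$.} The $n$ tautological points of $X(L)$ extend to $\cO_\nu$-points of the model. \'Etale locally on the model, an element of $E_0$ can be written as $a\,dx$ or $a\,dx/x$, with $a$ and $x$ regular functions. Besides, $\omega_{\nu_0}$ is generated by a form $t\cdot (dt/t)\wedge dy_2\wedge\dots\wedge dy_{3g-3}$ with $y_i\in\cO_{\nu_0}$. The forms in question are therefore $t$ times sums of wedge products of one-forms with logarithmic poles at $\nu$. Such a wedge product has at most a simple pole, and $\nu(t)>0$, which proves the assertion.

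If $\nu_0$ has a center on $I$, the assertion applies directly to $s\otimes\delta\otimes v$. Assume that it has none. Choose a finite separable extension $K_1/K_0$ such that $X$ has stable reduction at all valuations above $\nu_0$, and choose $b\in K_1$ of trace $1$. Our form is the trace of $bs\otimes\delta\otimes v$ from $L\otimes_{K_0}K_1$ to $L$. We may thus replace $K_0$ by $K_1$ and assume that $X$ has a stable model, at the cost of allowing $s$ to be any rational form. The special fiber is not ordinary, since otherwise $\nu_0$ would have a center on $I$.

If an element of $V$ had a pole of order $a>0$ with respect to $E_0$, its Frobenius pullback would have a pole of order $pa$, and its image under $c$ a pole of order at most $a$. Hence $V\subseteq E_0$. On the other hand, $V$ does not generate $E_0$, as $c$ is not an isomorphism on the special fiber. It follows that $\delta\in tE_0^{\otimes g}$. For $e\gg0$ we have $C^es\in t^{-1}\omega_{\nu_0}$, and then \eqref{product} gives
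\[ C^e(s\otimes\delta\otimes v)=C^e(s)\otimes\delta\otimes v\in\omega_{\nu_0}\otimes E_0^{\otimes n}. \qedhere \]
\end{proof}

\begin{cor}\label{reduction}
Let $n\geq g$. Assume that there are $s\in H^0(I,\omega_I)$ and $v\in V^{\otimes(n-g)}$ such that
\[ \sum_{\gamma\in G}\det(\gamma)\,\gamma s\otimes\gamma v\in H^0(I,\omega_I)\otimes V^{\otimes(n-g)} \]
is not nilpotent. Then $M_{g,n'}$ is not uniruled for any $n'\geq n$.
\end{cor}
\begin{proof}
A general $n$-pointed curve has no automorphisms, so $k(\cX^n)$ is a $G$-Galois algebra over $k(M_{g,n})$. The trace $\sum_\gamma\gamma(s\otimes\delta\otimes v)$ is eventually regular by Lemmas \ref{trace} and \ref{regular}, and it is not nilpotent by \eqref{product} and the hypothesis. Proposition \ref{criterion} settles the case $n'=n$. The general fibers of $M_{g,n'}\to M_{g,n}$ are open subsets of products of curves of genus $g$ and contain no rational curves. A uniruling of $M_{g,n'}$ would therefore give one of $M_{g,n}$.
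\end{proof}

\section{The Cartier operator and fixed loci of $p$-groups}

The map constructed in this section is a version for top forms of the Brauer homomorphism of Smith theory, normalized by a $q$-th root as in \cite{TV16}. Locally, it takes the diagonal of a power series. The interplay between diagonals and the Cartier operator goes back to \cite{Fur67, Del84}.

\begin{prop}\label{brauer}
Let $P$ be a cyclic group of order $q=p^m$ acting on a smooth $k$-scheme $U$ of pure dimension $qd$. Let $Z$ be an open subscheme of the fixed scheme $U^P$, and assume that the cotangent space of $U$ at every closed point of $Z$ is a free $k[P]$-module. Then $Z$ is smooth of pure dimension $d$, and there is an additive map
\[ \beta\colon H^0(U,\omega_U)^P\to H^0(Z,\omega_Z) \]
with the following properties:
\begin{enumerate}
\item\label{b1} $\beta$ commutes with $C$;
\item\label{b2} $\beta\big(\sum_{\sigma\in P/Q}\sigma s\big)=0$ if $Q$ is a proper subgroup of $P$ and $s\in H^0(U,\omega_U)^Q$;
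\item\label{b3} $\beta$ commutes with every automorphism of $U$ that centralizes $P$ and preserves $Z$;
\item\label{b4} the image of $\beta$ contains $(b\,dx_1\wedge\dots\wedge dx_d)|_Z$ for all $b,x_1,\dots,x_d\in H^0(U,\cO_U)$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $z\in Z$ be a closed point, and lift a $k[P]$-basis of $\mathfrak m_z/\mathfrak m_z^2$ to $x_1,\dots,x_d\in\mathfrak m_z\subseteq\cO_{U,z}$. The functions $x_{i,\sigma}=\sigma x_i$ are local coordinates on $U$, and $P$ permutes them. Formally at $z$, the fixed scheme is cut out by the differences $x_{i,\sigma}-x_i$. Hence $Z$ is smooth with local coordinates $x_1,\dots,x_d$, and $\Omega^1_U|_Z$ is a locally free $\cO_Z[P]$-module of rank $d$ with coinvariants $\Omega^1_Z$.

An $\cO_Z[P]$-linear endomorphism of this module has determinant equal to the $q$-th power of its determinant on coinvariants, as one sees by filtering by the powers of the augmentation ideal. After fixing an order on $P$, we therefore get an isomorphism $\iota\colon\omega_Z^{\otimes q}\to\omega_U|_Z$ such that
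\begin{equation}\label{iota}
\iota\big((\bar\alpha_1\wedge\dots\wedge\bar\alpha_d)^{\otimes q}\big)=\bigwedge_{\sigma\in P}\sigma(\alpha_1\wedge\dots\wedge\alpha_d)
\end{equation}
for all local sections $\alpha_i$ of $\Omega^1_U|_Z$, with images $\bar\alpha_i$ in $\Omega^1_Z$.

Let $s\in H^0(U,\omega_U)^P$. We claim that $s|_Z=\iota(\beta(s)^{\otimes q})$ for a section $\beta(s)$ of $\omega_Z$. Since $Z$ is reduced, such a section is unique and depends additively on $s$, so the claim is local. At $z$, write
\[ s=\sum_\mu a_\mu\prod_{i,\sigma}x_{i,\sigma}^{\mu_{i,\sigma}}\cdot\bigwedge_\sigma\bigwedge_i\frac{dx_{i,\sigma}}{x_{i,\sigma}}, \]
where all $\mu_{i,\sigma}$ are positive. The wedge product is $P$-invariant because $P$ has odd order, so $a_\mu$ only depends on the $P$-orbit of $\mu$. All monomials of one orbit have the same restriction to $Z$, and a non-trivial orbit has size divisible by $p$. Only the invariant exponents contribute to $s|_Z$. These are the $\mu=\Delta(\kappa)$ given by $\mu_{i,\sigma}=\kappa_i$, for $\kappa\in\bZ_{>0}^d$. Thus $\iota^{-1}(s|_Z)$ is the $q$-th power of the formal form
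\begin{equation}\label{diagonal}
\beta(s)=\sum_\kappa a_{\Delta(\kappa)}^{1/q}\,x^\kappa\frac{dx}{x}.
\end{equation}
An element of $\cO_{Z,z}$ that is a $p$-th power in the completion has zero differential, so it is a $p$-th power in $\cO_{Z,z}$. Applying this $m$ times proves the claim.

Property (\ref{b1}) follows from \eqref{cartier} and \eqref{diagonal}. Property (\ref{b2}) holds because a $p$-group acts trivially on a line bundle over the reduced scheme $Z$, and (\ref{b3}) holds because such an automorphism respects \eqref{iota}. For (\ref{b4}), apply $\beta$ to the invariant form $\bigwedge_\sigma\sigma(b\,dx_1\wedge\dots\wedge dx_d)$.
\end{proof}

\section{Ordinary Siegel cusp forms}

Here we prepare the input in genus two. Let $W$ be an $\bF_p$-vector space of dimension $2$, and let $\Ig$ be the moduli space of ordinary principally polarized abelian surfaces with a $W$-framing. It is a $\GL(W)$-torsor over the ordinary locus of the irreducible stack $\cA_2$, and it is a smooth scheme by the argument of Lemma \ref{igusa}. An automorphism of prime order $\ell$ of an abelian surface satisfies $\ell-1\leq4$. As $p\geq7$, all stabilizers of the action of $\GL(W)$ on $\Ig$ have order prime to $p$.

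Let $A$ be the coordinate ring of $A_2^{*,\ord}$, and let $\fb\subseteq A$ be the ideal of the boundary, which has codimension two. Then $B=H^0(\Ig,\cO_{\Ig})$ is the integral closure of $A$ in $k(\Ig)$. In particular $B$ is finite over $A$, and $\Ig$ is the complement of $V(\fb B)$ in $\Spec B$. For $j\geq0$ and $w\geq3$, we put
\[ \rho=\Sym^jW\otimes(\det W)^{\otimes(w-3)},\qquad S=\big(H^0(\Ig,\omega_{\Ig})\otimes\rho\big)^{\GL(W)}. \]

\begin{prop}\label{seed}
The $A$-module $S$ is finite. If $S_{j,w}$ contains a $p$-ordinary eigenform, then for every non-zero $a\in A$, the submodule $aS$ contains an element that is not nilpotent.
\end{prop}
\begin{proof}
The Kodaira--Spencer map identifies $\omega_{\cA_2}$ with $(\det E)^{\otimes3}$. A basis of $\det W$ thus gives a generator $\Theta$ of $\omega_{\Ig}$, on which $\GL(W)$ acts by $\det^3$. So $S$ is a submodule of the finite $A$-module $\widetilde S=B\Theta\otimes\rho$.

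We use Fourier expansions, for which we refer to \cite[Sections III.9 and V.1]{FC90}. Mumford's degenerating abelian surface has period coordinates $y_1,y_2,y_3$. It is framed by the logarithmic differentials of the torus $\mathbb G_m^2$, and for this framing $\Theta$ is an $\bF_p^\times$-multiple of $dy/y$. Therefore
\begin{equation}\label{fourier}
C\Big(\sum_Ta(T)y^T\Theta\Big)=\sum_Ta(pT)^{1/p}y^T\Theta,
\end{equation}
where $T$ runs over half-integral symmetric matrices. Since $\GL(W)$ permutes the components of $\Ig$ transitively, we have $C\Theta=\Theta$ on all of $\Ig$.

Let $f$ be an eigenform whose $T(p)$-eigenvalue $\lambda$ is a unit at a prime $\mathfrak p$ above $p$. Scale $f$ so that its Fourier coefficients $a(T)$ are algebraic, $\mathfrak p$-integral and not all zero modulo $\mathfrak p$. The $T$-th coefficient of $T(p)f$ is $a(pT)$ plus terms divisible by $p^{w-2}$ (see \cite{Ara83} or \cite[Section 10]{CvdG15}), so $a(pT)\equiv\lambda a(T)\pmod{\mathfrak p}$. By the $q$-expansion principle, the reduction of $f$ is a section of
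\[ \Sym^jE\otimes(\det E)^{\otimes w}=\omega_{\cA_2}\otimes\Sym^jE\otimes(\det E)^{\otimes(w-3)}. \]
It defines an element $\eta_0\in S$, which is not nilpotent by \eqref{fourier}.

Write $\eta_0=\sum_if_i\Theta\otimes\rho_i$, where $f_i\in B$ and $(\rho_i)$ is a basis of $\rho$. Framings of the universal semi-abelian scheme extend $\Ig$ to a finite \'etale cover of the ordinary locus of a toroidal compactification. This cover surjects onto $\Spec B$, and the $f_i$ vanish on its boundary because $f$ is a cusp form. Hence $f_i\in\sqrt{\fb B}$. The elements
\[ \eta_r=\sum_if_i^{p^r}\Theta\otimes\rho_i \]
belong to $S$, because $\det^3\otimes\rho$ is defined over $\bF_p$. They satisfy $C^r\eta_r=\eta_0$, so they are not nilpotent. They tend to zero $\fb$-adically in $\widetilde S$, hence also in $S$ by the Artin--Rees lemma.

Now consider the $A$-submodule $S'=\sum_{e\geq0}C^e(aS)$ of $S$. As $\Ig$ is smooth, \eqref{cartier} shows that $\sum_eC^e(a\,\omega_{\Ig})=\omega_{\Ig}$. The sum over $\GL(W)$ is an $A$-linear map $\widetilde S\to S$ that commutes with $C$. It is surjective away from $V(\fb)$, since the stabilizers there have order prime to $p$. So $S/S'$ is supported on $V(\fb)$, and $\fb^NS\subseteq S'$ for some $N$. We conclude that $\eta_r\in S'$ for $r\gg0$. If all elements of $aS$ were nilpotent, then so would be all elements of $S'$, which is not the case.
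\end{proof}

\begin{lem}\label{existence}
The space $S_{j,w}$ contains a $p$-ordinary eigenform in each of the following cases:
\begin{enumerate}
\item\label{e1} $(j,w)=(0,10)$, and $p$ does not divide the $p$-th coefficient of the normalized cusp form of weight $18$ for $\SL_2(\bZ)$;
\item\label{e2} $(j,w)=(0,p+1)$, and $p=11$ or $p\geq17$;
\item\label{e3} $(j,w)=(6,8)$, and $p\in\{7,13\}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $w$ be even, and let $\sum a_nq^n$ be a normalized cuspidal eigenform of weight $2w-2$ for $\SL_2(\bZ)$. Its Saito--Kurokawa lift is an eigenform in $S_{0,w}$ with $T(p)$-eigenvalue $a_p+p^{w-1}+p^{w-2}$ (see \cite[Section 6]{EZ85}). This gives (\ref{e1}).

In case (\ref{e2}), the curve $X_0(p)$ has positive genus, so there is a newform of weight $2$ and level $p$. Its $U_p$-eigenvalue is $\pm1$. By \cite[Th\'eor\`eme 11]{Ser73}, it is congruent to a cusp form of level one and weight $p+1$, and hence, after multiplying by $E_{p-1}$, to one of weight $2p$. Since $T_p\equiv U_p$ modulo $p$, some cuspidal eigenform of level one and weight $2p$ has $a_p$ a unit at a prime above $p$. We take its Saito--Kurokawa lift.

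Finally, $S_{6,8}$ has dimension one. The operators $T(7)$ and $T(13)$ act on it by
\[ -107822000\equiv1\pmod 7\qquad\text{and}\qquad 9952079500\equiv-1\pmod{13} \]
respectively (see \cite[Appendix C]{CL19}, and also \cite[Section 6]{FvdG04} for the first value).
\end{proof}

\section{From genus two to genus $p^m+1$}

In this last section, we prove Theorems \ref{thmA} and \ref{thmB}. Put $q=p^m$, $g=q+1$ and $P=\bZ/q\bZ$. An ordinary smooth curve $D_0$ of genus two has a connected \'etale $P$-cover $X_0\to D_0$. The curve $X_0$ has genus $g$, and it is ordinary by the Deuring--Shafarevich formula \cite{Cre84}. We let $V$ be its space of logarithmic differentials, and we form $G=\GL(V)$, $I$ and $R$ as in Section 3. The action of $P$ on $V$ is faithful by Lemma \ref{igusa}, so we regard $P$ as a subgroup of $G$. Let $\Gamma\subseteq G$ be its centralizer, let $N=\sum_{\sigma\in P}\sigma$, and let $W=V^P$. This is the space of logarithmic differentials of $D_0$, and we use it to form $\Ig$ and $A$ as in Section 5.

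\begin{lem}\label{linear}
We have $NV\neq0$. Moreover, every $\gamma\in\Gamma$ has the same determinant on $V$ and on $W$.
\end{lem}
\begin{proof}
The kernel of $H^1(D_0,\cO_{D_0})\to H^1(X_0,\cO_{X_0})$ is $\Hom(P,k)$, which has dimension at most one. By duality, the trace $H^0(X_0,\omega_{X_0})\to H^0(D_0,\omega_{D_0})$ is non-zero, so $NV\neq0$. A generator of $P$ thus has a Jordan block of size $q$ on $V$, and $V\cong\bF_p[P]\oplus\bF_p$. Then $V/W$ is a cyclic $\bF_p[P]$-module of dimension $q-1$. If it is non-zero, $\gamma$ acts on it with a single eigenvalue $\alpha\in\bF_p^\times$, hence with determinant $\alpha^{q-1}=1$.
\end{proof}

The group $P$ acts on the fibers of $\cX$ over the fixed scheme $I^P$. Let $Z\subseteq I^P$ be the open subscheme over which the fiber is smooth and this action is free. It contains the point given by $X_0$, and it is stable under $\Gamma$. For a curve $X$ parametrized by $Z$, the quotient $X/P$ is an ordinary curve of genus two with a $W$-framing. Taking its Jacobian defines a $\Gamma$-equivariant morphism
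\[ \pi\colon Z\to\Ig. \]

\begin{lem}\label{locus}
The following holds:
\begin{enumerate}
\item\label{l1} $Z\subseteq I$ satisfies the hypothesis of Proposition \ref{brauer} with $d=3$;
\item\label{l2} $\pi$ is \'etale;
\item\label{l3} there is $u\in k(Z)$ with $\sum_{\gamma\in\Gamma/P}\gamma u=1$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $z\in Z$ be a closed point with curve $X$. The cotangent space of $I$ at $z$ is $H^0(X,\omega_X^{\otimes2})$, which has dimension $3q$. Its space of invariants is $H^0(X/P,\omega_{X/P}^{\otimes2})$, of dimension $3$. A generator of $P$ therefore has three Jordan blocks, all of size $q$, which proves (\ref{l1}).

\'Etale covers and framings lift uniquely along nilpotent thickenings, so $Z\to\cM_2$ is \'etale. Since $\cM_2\to\cA_2$ is an open immersion and $\Ig\to\cA_2$ is \'etale, we obtain (\ref{l2}).

The stabilizer of $z$ in $\Gamma/P$ embeds in $\Aut(X/P)$, which has order prime to $p$. The trace from $k(Z)$ to its ring of $\Gamma/P$-invariants is thus surjective, giving (\ref{l3}).
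\end{proof}

From now on, $\beta\colon H^0(I,\omega_I)^P\to H^0(Z,\omega_Z)$ is the map of Proposition \ref{brauer}, and we view $k(Z)$ as an $A$-algebra through $\pi$. The next lemma says that the image of $\beta$ is large.

\begin{lem}\label{image}
Let $M\subseteq\omega_{k(Z)}$ be a finite $A$-submodule. Then there is a non-zero $a\in A$ such that $aM$ is contained in the image of $\beta$.
\end{lem}
\begin{proof}
Let $\overline R$ be the image of $R$ in $k(Z)$. By Lemma \ref{igusa}, $Z$ is locally closed in $\Spec R$, so $k(Z)$ is the total ring of fractions of $\overline R$. Let $M_0$ be the $\overline R$-module generated by the forms $dx_1\wedge dx_2\wedge dx_3$ with $x_i\in\overline R$. It spans $\omega_{k(Z)}$ over $k(Z)$, and it lies in the image of $\beta$ by Proposition \ref{brauer}(\ref{b4}).

We claim that $A$ is integral over $\overline R$. This can be checked on each component of $Z$. Let $X$ be the curve over the generic point of a component, and let $\cO$ be a discrete valuation ring of its function field containing the image of $R$. Since $I\to\Spec R$ is proper, $X$ has an ordinary stable model over $\cO$. The Jacobian of $X/P$ is an isogeny factor of the Jacobian of $X$, so it also has ordinary semi-abelian reduction. The induced morphism $\Spec\cO\to A_2^*$ thus lands in $A_2^{*,\ord}$, that is, $A\subseteq\cO$. As $\overline R$ is finitely generated over $k$, the claim follows.

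Consequently $\overline RM$ is a finite $\overline R$-module, and there is a non-zero-divisor $x\in\overline R$ with $x\overline RM\subseteq M_0$. Now $x$ is a unit of $k(Z)$, which is finite-dimensional over the fraction field of $A$. So $xA[x]$ contains a non-zero element $a$ of $A$, and $aM\subseteq x\overline RM\subseteq M_0$.
\end{proof}

\begin{thm}[Theorem \ref{thmB}]\label{main}
Assume that $S_{j,w}$ contains a $p$-ordinary eigenform, where $j<p$ and $w\geq5$. Then $M_{q+1,n}$ is not uniruled for $n>(j+2w-7)q$.
\end{thm}
\begin{proof}
Put $r=j+2(w-4)$. We will verify the hypothesis of Corollary \ref{reduction} for
\[ n=g+qr=(j+2w-7)q+1. \]

Write $\rho=\det W\otimes\rho'$ with $\rho'=\Sym^jW\otimes(\det W)^{\otimes(w-4)}$. Since $j<p$, we can embed $\Sym^jW$ in $W^{\otimes j}$ as the symmetric tensors. We also embed $\det W$ in $W^{\otimes2}$ as the alternating tensors. This gives $\Gamma$-equivariant inclusions $\rho'\subseteq W^{\otimes r}\subseteq V^{\otimes r}$. We claim that $\rho'\subseteq N(V^{\otimes r})$. Indeed, $N(V^{\otimes r})$ contains every pure tensor of $W^{\otimes r}$ that has a factor in $NV$. By Lemma \ref{linear}, $W$ has a basis $e_1,e_2$ with $e_1\in NV$, and as $w\geq5$, every element of $\rho'$ has $e_1\otimes e_2-e_2\otimes e_1$ as a factor. We may thus choose $v_1,\dots,v_{j+1}\in V^{\otimes r}$ such that the $Nv_i$ form a basis of $\rho'$.

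For $\eta\in S$, fix a basis of $\det W$ and write
\[ \pi^*\eta=\sum_i\eta_i\otimes Nv_i,\qquad\eta_i\in\omega_{k(Z)}. \]
By Lemma \ref{linear}, the invariance of $\eta$ gives $\det(\gamma)\gamma(\pi^*\eta)=\pi^*\eta$ for $\gamma\in\Gamma$, where the determinant is taken on $V$. Take $u$ as in Lemma \ref{locus}(\ref{l3}). Since $P$ acts trivially on $Z$ and lies in the kernel of $\det$, we get
\begin{equation}\label{astrace}
\sum_i\sum_{\gamma\in\Gamma}\det(\gamma)\,\gamma(u\eta_i)\otimes\gamma v_i=\sum_{\gamma\in\Gamma/P}\det(\gamma)\,\gamma(u\cdot\pi^*\eta)=\pi^*\eta.
\end{equation}

As $\eta$ runs through $S$, the forms $u\eta_i$ stay in a finite $A$-submodule of $\omega_{k(Z)}$. By Lemma \ref{image} and Proposition \ref{seed}, we can therefore choose a non-nilpotent $\eta\in S$ such that $u\eta_i=\beta(s_i)$ for some forms $s_i\in H^0(I,\omega_I)^P$. Being invariant, each $C^e\eta$ is non-zero on every component of $\Ig$. Since $\pi$ is \'etale and $Z$ is non-empty, $\pi^*\eta$ is not nilpotent. So one of the summands indexed by $i$ in \eqref{astrace} is not nilpotent. Set $s=s_i$ and $v=v_i$ for this index. Then there is a linear form $\ell\colon V^{\otimes r}\to\bF_p$ such that
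\[ \zeta=\sum_{\gamma\in\Gamma}\det(\gamma)\,\ell(\gamma v)\,\gamma\beta(s)\in H^0(Z,\omega_Z) \]
is not nilpotent.

We now pass from $\Gamma$ to $G$. Put $\mathbf v=\bigotimes_{\sigma\in P}\sigma v\in V^{\otimes qr}$ and
\[ \Omega=\sum_{\gamma\in G}\det(\gamma)\,\gamma s\otimes\gamma\mathbf v. \]
Applying the linear form $\bigotimes_{\sigma\in P}(\ell\circ\sigma^{-1})$ to the second factor of $\Omega$ yields
\[ \xi=\sum_{\gamma\in G}\epsilon(\gamma)\,\gamma s,\qquad\text{where }\epsilon(\gamma)=\det(\gamma)\prod_{\sigma\in P}\ell(\sigma^{-1}\gamma\sigma v)\in\bF_p. \]
The function $\epsilon$ is invariant under conjugation by $P$. As $s$ is $P$-invariant, the conjugation orbit of an element $\gamma$ with stabilizer $Q\subseteq P$ contributes
\[ \epsilon(\gamma)\sum_{\sigma\in P/Q}\sigma(\gamma s) \]
to $\xi$, and $\gamma s$ is $Q$-invariant. So $\xi$ is $P$-invariant, and by Proposition \ref{brauer}(\ref{b2}) only the elements $\gamma\in\Gamma$ contribute to $\beta(\xi)$. For these,
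\[ \epsilon(\gamma)=\det(\gamma)\ell(\gamma v)^q=\det(\gamma)\ell(\gamma v). \]
Proposition \ref{brauer}(\ref{b3}) now gives $\beta(\xi)=\zeta$. Because $\beta$ commutes with $C$, the form $\xi$ is not nilpotent, and hence neither is $\Omega$. Corollary \ref{reduction}, applied to $s$ and $\mathbf v$, finishes the proof.
\end{proof}

\begin{cor}[Theorem \ref{thmA}]
Let $g=p^m+1$. Then $M_{g,n}$ is not uniruled for $n>\max(15,2p-5)(g-1)$. If $p$ does not divide the $p$-th coefficient of the normalized cusp form of weight $18$ for $\SL_2(\bZ)$, it is not uniruled for $n>13(g-1)$.
\end{cor}
\begin{proof}
Combine Theorem \ref{main} with Lemma \ref{existence}. In the three cases of that lemma, $j+2w-7$ equals $13$, $2p-5$ and $15$ respectively, and the last two cases cover all primes $p\geq7$.
\end{proof}

\end{document}
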